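\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
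\newcommand{\fq}{\mathfrak{q}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\title{On wall-crossing for stable degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable degenerations in a family of log Fano fibration germs change across only finitely many walls as the boundary coefficients vary. This covers klt singularities and K\"ahler--Ricci soliton degenerations, and it holds on the whole range of coefficients, with no lower bound on any volume. As applications, the local volume of a klt singularity is a semi-algebraic function of the coefficients, and wall crossing for K-semistability is finite for log Fano pairs, log Fano cones and solitons.
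\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every klt singularity and every log Fano pair has a canonical K-semistable degeneration, induced by the minimizer of a functional on valuations \cite{Li18, Xu20, XZ25, BLXZ23}. Sun and Zhang \cite{SZ24} placed the two cases in the common framework of Fano fibration germs, where the \emph{stable degeneration} was constructed in \cite{HMQWZ26}. A log Fano pair is K-semistable exactly when its minimizer is trivial. It is therefore natural to ask whether wall crossing for K-stability comes from a wall crossing theorem for the stable degeneration itself.

For K-semistability, Zhou \cite{Zho23a} proved that a family of pairs $(X,cD)$ with $D\sim_\bQ-K_X$ has finitely many walls, after the smoothable case in \cite{ADL24}. He treated several proportional divisors in \cite{Zho23b}. For arbitrary divisors, Liu and Zhou \cite{LZ24} obtained a finite semi-algebraic chamber decomposition when the volume is bounded away from zero, and conjectured that this condition is unnecessary; see also \cite{Zho25}. For singularities, one has Lipschitz estimates and ACC for local volumes \cite{HLQ20, HLQ24}, and K-semistable cones with local volume bounded below are bounded \cite{XZ24}. In this paper we treat all fibers, semistable or not, and we allow the volume to tend to zero.

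Let $B$ be a smooth variety and $\mZ\to B$ an affine morphism of finite type with a section $o$. Let $\mX\to\mZ$ be a projective morphism such that $\mX\to B$ is flat with normal fibers of dimension $d$. Let $\mD_1,\dots,\mD_k$ be effective Weil divisors on $\mX$ containing no fiber, and put $\Delta_c:=\sum c_j\mD_j$. We fix a rational polytope $P\subset\bR^k_{\geq0}$ with relative interior $P^\circ$. We assume that for every $c\in P^\circ$, the divisor $K_{\mX/B}+\Delta_c$ is $\bR$-Cartier and every fiber
$$(\mX_t,\Delta_{c,t})\to\mZ_t\ni o_t$$
is a log Fano fibration germ. On $\partial P$ the pairs may be strictly log canonical, and the anti-log-canonical divisors need not be big. We write $\W(t,c)$ for the weighted volume of the fiber (Section \ref{sec:wv}). Our goal is the following.
\begin{enumerate}
\item Describe the functions $c\mapsto\W(t,c)$.
\item Cut $P^\circ$ into finitely many chambers on which the stable degenerations do not change.
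\end{enumerate}
Below, \emph{definable} refers to the o-minimal structure $\bR_{\exp}$.

\begin{theorem}\label{thm:main}
There are a finite stratification of $B$ and a finite partition of $P^\circ$ into definable cells with the following properties.
\begin{enumerate}
\item The function $\W(t,\cdot)$ on $P^\circ$ is continuous and definable, and it depends only on the stratum containing $t$.
\item For every $t\in B$, the stable degeneration of the fiber over $t$, together with the degenerations of the divisors $\mD_{j,t}$, is the same up to isomorphism for all rational $c$ in one cell.
\end{enumerate}
If $\mX=\mZ$, that is, for a family of klt singularities, then the functions $c\mapsto\hvol(o_t,\mX_t,\Delta_{c,t})$ are semi-algebraic over $\bQ$, and the cells can be chosen so as well.
\end{theorem}

The Reeb vector of the degeneration usually moves inside a cell. The simplest local case reads as follows.

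\begin{corollary}
Let $x\in X$ be a klt singularity and $D$ an effective $\bQ$-Cartier divisor through $x$. There are algebraic numbers $0=c_0<c_1<\dots<c_{s+1}=\lct_x(X;D)$ such that on each interval $(c_j,c_{j+1})$, the function $\hvol(x,X,cD)$ is algebraic and the K-semistable cone degeneration is independent of the rational number $c$.
\end{corollary}

We then apply the result to K-semistable loci.

\begin{theorem}\label{thm:kss}
\begin{enumerate}
\item Suppose $\mZ=B$, so that the fibers are log Fano pairs. There is a finite semi-algebraic partition of $P^\circ$ such that
$$B_c:=\{t\in B\mid (\mX_t,\Delta_{c,t})\text{ is K-semistable}\}$$
does not change as $c$ varies in one piece.
\item Let $\mZ$ be arbitrary, and suppose a torus acts fiberwise on the family, preserving the $\mD_j$ and $o$. For $t\in B$, consider the set of all $(c,\xi)$ such that $(\mX_t,\Delta_{c,t},\xi)$ is K-semistable, in the sense that the toric valuation $\wt_\xi$ minimizes the weighted volume. These sets are definable, and only finitely many of them occur.
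\end{enumerate}
\end{theorem}

Part (1) contains \cite[Theorem 1.1]{Zho23a}, as well as the semi-algebraicity of K-semistable domains conjectured in \cite[Section 1.5]{LZ24}; see Remark \ref{rk:compare}. Part (2) covers log Fano cones and solitons. We do not discuss K-polystable degenerations or moduli spaces.

The strategy is to show that all minimizers lie in finitely many cones of valuations on which the associated graded ring is constant. Following \cite{Xu20, BLX22}, bounded complements put the minimizers in finitely many cones. On one such cone, however, infinitely many graded rings may occur. Theorem \ref{thm:core} shows that the minimizers meet only finitely many of them. As $c$ approaches $\partial P$, the weights of the minimizer may grow at several different rates, and the estimate given by minimality degenerates. We deal with these rates one at a time.

\section{Preliminaries}

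We work over $\bC$. A normal variety is of \emph{klt type} if it carries a klt boundary.

\subsection{Weighted volumes}\label{sec:wv}

A \emph{log Fano fibration germ} $(X,\Delta)\to Z\ni o$ consists of a klt pair, a projective contraction to an affine variety and a closed point, such that $-K_X-\Delta$ is ample. Let $d=\dim X$. We consider valuations $v$ on $X$ of finite log discrepancy whose center lies over $o$. For an ample $\bQ$-divisor $L$, put
$$\I(L,v):=\lim_{m}\frac{d!}{m^d}\sum_\lambda e^{-\lambda/m}\dim\gr_v^\lambda H^0(X,mL),\qquad \W(v):=e^{A_{X,\Delta}(v)}\,\I(-K_X-\Delta,v).$$
The \emph{weighted volume} of the germ is $\inf_v\W(v)$; see \cite{SZ24, HMQWZ26}. When $X=Z$ we have $\I=d!\vol(v)$. In this case the weighted volume is $d!\,(e/d)^d\,\hvol(o,X,\Delta)$, and the two functionals have the same minimizer up to scaling.

\begin{theorem}[{\cite[Theorem 1.1 and Section 6]{HMQWZ26}}]\label{thm:sd}
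If $\Delta$ is a $\bQ$-divisor, then $\W$ has a unique minimizer $v$. It is an lc place of a $\bQ$-complement $\Theta\geq\Delta$, and the graded ring of $v$ on the section ring of $-K_X-\Delta$ is finitely generated. The induced degeneration, called the stable degeneration, is K-semistable.
\end{theorem}

The cases $X=Z$ and $Z=o$ are \cite{XZ25} and \cite{BLXZ23}. The paper \cite{HMQWZ26} minimizes a functional $\mathbf H\leq\log\W$ which agrees with $\log\W$ at lc places of complements, so the minimizers coincide.

Directly from the definition, and by multiplying by sections which do not vanish at the center of $v$, we get
\begin{equation}\label{eq:mono}
\I(aL,v)=a^d\,\I(L,av),\qquad \I(L,v)\leq\I(L',v)\ \text{ if $L'-L$ is nef}.
\end{equation}
Thus $\I$ extends by continuity to ample $\bR$-divisors, and $\W$ is defined for real coefficients. On a fiber of our family we write $L_c=-K_X-\Delta_c$, $A_c$ and $\W_c$, and we write $v_c$ for the minimizer.

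\begin{lemma}\label{lem:basic}
We have $A_c(v_c)\leq d$. For any set of valuations stable under scaling, the infimum of $\W_c$ over this set is continuous in $c\in P^\circ$.
\end{lemma}

\begin{proof}
For $a\geq1$, \eqref{eq:mono} gives $\I(L,v/a)\leq a^d\I(L,v)$. Hence $(1-1/a)A_c(v_c)\leq d\log a$, and we let $a\to1$. If $c'$ is close to $c$, then $(1+\eta)c-c'\in\eta P$, so $\W_{c'}(v)\leq(1+\eta)^d\,\W_c((1+\eta)v)$. The same holds with $c$ and $c'$ exchanged.
\end{proof}

\subsection{Complements}

Let $X$ be of Fano type over $Z$, and let $z\in Z$ be a point, not necessarily closed. A \emph{complement} is an effective $\bR$-divisor $\Theta$ such that, over a neighborhood of $z$, the pair $(X,\Theta)$ is lc and $K_X+\Theta\sim_\bR0$. It is an \emph{$N$-complement} if $N(K_X+\Theta)\sim0$ there, and a \emph{$\bQ$-complement} if this holds for some $N$.

An effective divisor $\Lambda$ is \emph{complementary} if $\Lambda\leq\Theta$ for some complement $\Theta$. It is \emph{$v$-complementary} if $\Theta$ can be chosen with $v$ as an lc place. Both conditions are convex. By \cite[Corollary 1.4.3]{BCHM10}, finitely many divisorial lc places of a complement can be extracted on a $\bQ$-factorial model of Fano type over $Z$.

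\begin{theorem}[{\cite{Bir19}, \cite[Theorems 1.8 and 1.10]{HLS24}}]
Fix the dimension and a DCC set. There are $N$ and a finite set of positive numbers such that every complementary divisor with coefficients in the DCC set is bounded above by a convex combination $\sum a_l\Theta_l$ of $N$-complements, with all $a_l$ in the finite set.
\end{theorem}

The coefficients of $\sum a_l\Theta_l$ lie in a finite set. Applying the theorem to coefficients of the form $(1-1/i)b$, we get the following.

\begin{corollary}\label{cor:hls}
Fix the dimension and a finitely generated monoid in $\bR_{\geq0}$. There are $\delta,a_0>0$ and $N$ with the following property. If $\Lambda$ has coefficients in the monoid and $(1-\delta)\Lambda$ is complementary, then $\Lambda\leq\sum a_l\Theta_l$ for a convex combination of $N$-complements with $a_l\geq a_0$.
\end{corollary}

The next lemma is a local variant of the gap argument in \cite[Lemma 5.3]{Zho23a}.

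\begin{lemma}\label{lem:tangent}
Fix $n$, $b\in\bR^p_{\geq0}$ and $e\in\bR^p$, with $e_l\geq0$ whenever $b_l=0$. Then the following holds for all $e'$ in a neighborhood of $e$.

Let $Y$ be of klt type and dimension $n$, let $F_1,\dots,F_p$ be effective Weil divisors, and put $F(b)=\sum b_lF_l$. Suppose that $F(e)$ is $\bR$-Cartier, and that $(Y,F(b))$ and $(Y,F(b+\lambda e'))$ are lc for some $\lambda>0$ with $b+\lambda e'\geq0$. Then $(Y,F(b+\lambda'e))$ is lc for $0<\lambda'\ll1$.
\end{lemma}

\begin{proof}
Take $\delta$ from Corollary \ref{cor:hls} for the monoid generated by $1$ and the $b_l$. Choose $s>0$, independent of $e'$, with $b+se'\geq(1-\delta)b$. Let $z$ be the generic point of an lc center of $(Y,F(b))$.

We claim that $(Y,F(b+se'))$ is lc at $z$. Otherwise, for some $0<s'<s$ the pair $(Y,F(b+s'e'))$ is lc at $z$ and has an lc place $G$, with center containing $z$, which is not an lc place of $(Y,F(b))$. Extract $G$ and apply Corollary \ref{cor:hls}. We get a complement $\Theta\geq F(b)$ at $z$ having $G$ as an lc place. The divisor $\Theta-F(b)$ is effective and $\bR$-Cartier, so it misses the lc center $z$. This is a contradiction.

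Now apply Corollary \ref{cor:hls} to the entries of $b+se$. If $e'$ is close enough to $e$, it shows that $(Y,F(b+se))$ is lc at $z$. Thus $F(e)$ has non-positive order along every lc place of $(Y,F(b))$, which proves the lemma.
\end{proof}

\subsection{Definable sets}

The real field with exponentiation is o-minimal \cite{Wil96}. We use that infima of definable families of functions are definable, and that finitely many definable sets admit a common finite cell decomposition \cite{vdD98}. The same holds for sets which are semi-algebraic over $\bQ$.

\section{Log canonical places of a singularity}\label{sec:places}

In this section and the next, $x$ is a closed point of an affine variety $C$ of klt type and dimension $n\geq2$, with local ring $(R,\fm)$. Complements are taken at $x$. We fix a $\bQ$-complement $\Theta^\circ$ and a log resolution of $(C,\Theta^\circ)$. We also fix lc places $(y_1=0),\dots,(y_r=0)$ on it, and a component $V$ of their intersection which lies over $x$.

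Put $\Bbbk=\bC(V)$ and $\sigma=\bR^r_{\geq0}$. For $\xi\in\sigma^\circ$, let $v_\xi$ be the monomial valuation with weights $\xi$. By Izumi's inequality, $\widehat R\subset\Bbbk[[y]]$. So we have initial forms $\ini_\xi f$ and a subalgebra $\gr_\xi R\subset\Bbbk[y]$. An element $hy^m$ with $h\in\Bbbk$ is called \emph{homogeneous} of weight $m$.

If $\xi$ is rational, then $v_\xi$ is a multiple of $\ord_E$ for a divisor $E$. By \cite{BCHM10} there is a birational morphism $Y_E\to C$ with exceptional locus $E$ and $-E$ ample. The variety $Y_E$ is of klt type, and $\gr_\xi R$ is finitely generated.

We say that $f\in\widehat R$ is \emph{linear} on an open cone $\tau\subset\sigma^\circ$ if $\ini_\xi f$ is the same homogeneous element $\ini f$ for all $\xi\in\tau$. On a closed subcone of $\tau\cup\{0\}$, we may then replace $f$ by an element of $R$ which is $\fm$-adically close to it.

\subsection{Directions}

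A \emph{direction} is a valuation of $\Bbbk(y)$ of the form
$$u\Big(\sum h_my^m\Big)=\min_m\big(u_0(h_m)+\zeta(m)\big),$$
where $u_0$ is a trivial or divisorial valuation of $\Bbbk$ and $\zeta\in\bR^r$. Vectors in $\bR^r$ are directions, and they can be added to any direction. Adjunction from $\Theta^\circ$ gives a sub-lc pair on $V$. Let $A^\circ(u)\geq0$ be the log discrepancy of $u_0$ for this pair.

After blowing up centers in $V$, the divisor of $u_0$ is cut out on $V$ by a transversal divisor. On this model we get monomial valuations $v_{\xi+su}$ such that, for each $f$ and $0\leq s\ll1$,
\begin{equation}\label{eq:dir}
v_{\xi+su}(f)=v_\xi(f)+s\,u(\ini_\xi f),\qquad A_{C,\Theta^\circ}(v_{\xi+su})=sA^\circ(u).
\end{equation}

Let $\Lambda=\Theta^\circ+\sum d_l\dv f_l$, where $d_l\in\bR$ and the $f_l\in R$ are linear on $\tau$. We then call $\Lambda$ linear on $\tau$, and put
$$a_\Lambda(u):=A^\circ(u)-\sum d_l\,u(\ini f_l),\qquad m_\Lambda:=-\sum d_l\wt(\ini f_l).$$
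Thus $a_\Lambda(u+\zeta)=a_\Lambda(u)+\zeta(m_\Lambda)$, and $A_{C,\Lambda}(v_{\xi+su})=\xi(m_\Lambda)+s\,a_\Lambda(u)$.

For a finite set $H$ of homogeneous elements, let $\mU(H)$ be the set of directions which are non-negative on $H$. Take a log resolution of the pair on $V$ and of the coefficients of $H$ and of the $\ini f_l$. Retracting $u_0$ to this model preserves all $u(h)$ and $u(\ini f_l)$. It strictly decreases $A^\circ(u)$ unless $u_0$ is toroidal \cite[Corollary 5.4]{JM12}. The toroidal members of $\mU(H)$ span finitely many rational polyhedral cones, on which $a_\Lambda$ is linear. Hence the condition $a_\Lambda\geq0$ on $\mU(H)$ can be checked on finitely many rational \emph{test directions}, independent of the $d_l$.

\begin{lemma}\label{lem:dual}
Let $\Lambda$ be effective and linear on an open convex cone $\tau$.
\begin{enumerate}
\item If $\xi\in\tau$ and $\Lambda$ is $v_\xi$-complementary, then $a_\Lambda(u)\geq0$ for every direction $u$ which is non-negative on $\gr_\xi R$. In particular $m_\Lambda\in\bR^r_{\geq0}$.
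\item Let $H$ consist of the initial forms of finitely many elements of $\fm\widehat R$ which are linear on $\tau$. Suppose $a_\Lambda\geq0$ on $\mU(H)$. Then for every finite set $\Xi\subset\tau$, some complement $\Theta\geq\Lambda$ has all $v_\xi$ with $\xi\in\Xi$ as lc places.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\Theta\geq\Lambda$ be a complement having $v_\xi$ as an lc place. Then $\Theta-\Lambda$ is a non-negative combination of divisors of elements of $R$. Differentiate $A_{C,\Theta}(v_{\xi+su})\geq0$ at $s=0$.

For (2), the hypotheses define a rational polyhedron in the $d_l$, so we may assume that $\Lambda$ is rational. Put
$$\Pi:=\Big\{\alpha\in\bR^H_{\geq0}\ \Big|\ \sum\alpha_h\wt(h)=m_\Lambda\Big\}.$$
This rational polytope is non-empty by Farkas' lemma. For every direction $u$, linear programming duality gives
$$\min_{\alpha\in\Pi}\sum\alpha_hu(h)=\max\{-\zeta(m_\Lambda)\mid u+\zeta\in\mU(H)\}\leq a_\Lambda(u).$$
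Let $N$ be sufficiently divisible. Let $h^*$ be a general linear combination of the monomials $\prod h^{N\alpha_h}$, where $\alpha$ runs through the vertices of $\Pi$. It is homogeneous of weight $Nm_\Lambda$. By Bertini's theorem on a resolution of $V$, we have $u(h^*)\leq Na_\Lambda(u)$ for all $u$.

Lift $h^*$ to an element $f\in R$ which is linear on an open cone containing $\Xi$, and put $\Theta=\Lambda+\frac1N\dv f$. Then $m_\Theta=0$, and $a_\Theta\geq0$ on all directions. It remains to see that $(C,\Theta)$ is lc.

Let $E$ correspond to a rational point of this cone, so that $A_{C,\Theta}(E)=0$. The divisor $E$ is birational to the product of $V$ and a torus. Since $m_\Theta=0$, the different on the normalization of $E\subset Y_E$ is crepant birational to the product of a toric pair and the sub-pair on $V$ with log discrepancies $a_\Theta$. It is therefore lc. As $E$ is the whole fiber over $x$, we conclude by inversion of adjunction \cite{Kaw07}.
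\end{proof}

\subsection{Adapted bases}

Degenerations along several lc places are used in \cite{LXZ22, XZ25}, and their Rees algebras are studied in \cite{Che25}. Proposition \ref{prop:basis} is a local form of the valuative independence theorem of Blum and Liu \cite{BL26}. We give proofs, since we also need the injectivity statement below.

\begin{lemma}\label{lem:rees}
Let $E_1,\dots,E_N$ be distinct divisorial lc places of a complement $\Theta$. For $a\in\bZ^N$ put $I_a=\{f\in R\mid\ord_{E_j}f\geq a_j\text{ for all }j\}$, and let $\mC=\bigoplus_aI_at^{-a}$. For $0\neq g\in R$ put $\tilde g=g\prod t_j^{-\ord_{E_j}g}$.
\begin{enumerate}
\item The sequence $t_1,\dots,t_N$ is regular in $\mC$.
\item If $\Theta\geq\epsilon\dv g$ for some $\epsilon>0$, then $\tilde g$ is a non-zero-divisor on $\mC/(t_1,\dots,t_N)$.
\item If $N=1$ and $\Theta\geq\dv g$, then $\mC/(t_1,\tilde g)$ is reduced.
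\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\ord_{E_j}$ monomially to $C\times\mathbb A^N$, giving $t_j$ weight one and the other $t_l$ weight zero. These extensions are lc places of $\Theta\times\mathbb A^N+\sum(t_j=0)$. Extract them, and let $G$ be the strict transform of $\sum(t_j=0)$. Then $\mC$ is the ring of functions on the complement of $G$. So $\Spec\mC$ is an open subset of the ample model of $G$ over $C\times\mathbb A^N$.

This model is a birational contraction of a model of Fano type. Hence $\Spec\mC$ is of klt type, and in particular Cohen--Macaulay. It carries an lc boundary which is at least $\sum\dv t_j+\epsilon\dv\tilde g$. At a point of an lc pair, the coefficients of Cartier divisors in the boundary add up to at most the codimension \cite[18.22]{Kol92}. So any $q$ of these functions vanish together in codimension at least $q$, which gives (1) and (2).

In case (3), equality holds at the generic points of $(t_1=\tilde g=0)$, so the pair is simple normal crossing there. The quotient is Cohen--Macaulay and generically reduced, hence reduced.
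\end{proof}

\begin{proposition}\label{prop:basis}
There is a topological basis $\{\theta\}$ of $\widehat R$ over $\bC$ such that
$$v_\xi\Big(\sum c_\theta\theta\Big)=\min_{c_\theta\neq0}v_\xi(\theta)\qquad\text{for all }\xi\in\sigma^\circ.$$
\end{proposition}

\begin{proof}
First take finitely many rational rays in $\sigma^\circ$, and lift bases of all the spaces $I_a/\sum_jI_{a+e_j}$. By Lemma \ref{lem:rees}(1), the graded ring of $\mC$ for the ideal $(t)$ is $(\mC/(t))[t]$. So the lifts with index at least $a$ give bases of the successive quotients of the filtration $\big(\sum_{|e|=s}I_{a+e}\big)_{s\geq0}$ of $I_a$, where $e\in\bN^N$. By Izumi's inequality this filtration defines the $\fm$-adic topology. Thus every $\widehat I_a$ is spanned by a subset of one topological basis.

It follows that the valuation ideals of all rational $\xi\in\sigma^\circ$ generate a distributive lattice. Their annihilators generate a distributive lattice of finite-dimensional subspaces of $\bigcup_s(R/\fm^s)^*$. In each member, choose a basis of a complement to the sum of all smaller members. By distributivity, these vectors together form a basis, and each member is spanned by a subset of it. The dual basis works for rational $\xi$, and then for all $\xi$ by continuity.
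\end{proof}

\section{Finiteness of graded rings}

We keep the notation of Section \ref{sec:places}. Fix a non-principal ultrafilter on $\bN$. Limits, the symbols $O$, $o$, $\gg$, and the words ``almost all $i$'' refer to it. Let $\mE\subset\fm\setminus\{0\}$ be a set with the following property: whenever $f\in\fm$ is linear on an open cone, some element of $\mE$ is linear on this cone with the same initial form.

\begin{theorem}\label{thm:core}
Let $\xi_i\in\sigma^\circ$ and $v_i=v_{\xi_i}$. Let $\Lambda_i$ be effective divisors supported in a fixed divisor, with $K_C+\Lambda_i$ $\bR$-Cartier. Assume the following.
\begin{enumerate}
\item For each $0\neq m\in\bZ^r$, we have $\xi_i(m)\neq0$ for almost all $i$.
\item The numbers $A_{C,\Lambda_i}(v_i)$ are bounded.
\item There is $\kappa>0$ such that $\Lambda_i+\frac{\kappa}{v_i(f)}\dv f$ is $v_i$-complementary for all $i$ and all $f\in\mE$.
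\end{enumerate}
Then almost all $\xi_i$ lie in an open rational polyhedral cone on which $\gr_\xi R$ is one fixed $\bZ^r$-graded, finitely generated subalgebra of $\Bbbk[y]$.
\end{theorem}

Call an open rational polyhedral cone in $\sigma^\circ$ a \emph{neighborhood} if it contains almost all $\xi_i$. By (1) and Dickson's lemma, every non-zero $f\in\widehat R$ is linear on some neighborhood. In this section $\ini f$, $a_\Lambda$ and $m_\Lambda$ are taken on such a neighborhood.

Let $\mS$ be the graded algebra spanned by all $\ini f$ with $f\in\widehat R$. The elements $\ini\theta$ form a basis of $\mS$. The letter $H$ denotes a finite set of homogeneous elements of $\mS$ of non-zero weight. Put
$$\mQ:=\{\Lambda\geq0\mid K_C+\Lambda\text{ is $\bR$-Cartier and }a_\Lambda\geq0\text{ on }\mU(H)\text{ for some }H\}.$$
This is a convex set containing $\Theta^\circ$.

\subsection{Working at one scale}\label{sec:scale}

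Let $\mu=(\mu_i)$ be a bounded positive sequence, or the zero sequence. For $m\in\bN^r$ put $|m|=\lim\mu_i\xi_i(m)\in[0,\infty]$, and put $|h|=|\wt h|$ for homogeneous $h$. Split $\{1,\dots,r\}$ into $K_0,K_1,K_2$ according as $|y_j|$ is zero, finite and positive, or infinite. Let $w\in\bR^r$ have entries $|y_j|$ on $K_1$ and zero elsewhere, and let $w'$ be the indicator vector of $K_2$.

Let $J_\ell$ be the monomial ideal spanned by the $y^m$ with $|m|>\ell$. The ideals $\fp=R\cap J_0$ and $\fq=\bigcap_\ell(R\cap J_\ell)$ are prime. Write $\dim R/\fp=b$ and $\dim R/\fq=b+b'$. Both quotients embed in function fields of strata, on which $f\mapsto\wt(\ini f)$ is an Abhyankar valuation. The restriction of an Abhyankar valuation to a subfield is Abhyankar. So the initial forms of $R\setminus\fp$ and of $R\setminus\fq$ have transcendence degree $b$ and $b+b'$.

Choose $g_1,\dots,g_b\in\fm\setminus\fp$ with algebraically independent initial forms, and put $\mA=\bC[\ini g_1,\dots,\ini g_b]$. We always assume that $H$ contains these initial forms. Let
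$$\rho(\ell),\qquad\rho_H(\ell),\qquad\rho_\xi(\ell)$$
be the ranks over $\mA$ of the images of $\mS$, $\bC[H]$ and $\gr_\xi R$ in $\Bbbk[y]/J_\ell$.

\begin{lemma}\label{lem:fujita}
The ranks $\rho(\ell)$ are finite. For every $0<\eta<1$ and every sufficiently large $H$,
\begin{equation}\label{eq:fujita}
\rho(\ell)<\rho_H(\ell)+\rho_H(\eta\ell/2)\qquad\text{for }\ell\gg0.
\end{equation}
\end{lemma}

\begin{proof}
Take finitely many homogeneous elements of $\mS\setminus J_\ell$ which are independent over $\mA$. For a suitable $\xi$, they and the $\ini g_j$ are $\xi$-initial forms of elements of $R$. The lifts are then independent over $\bC[g]$ in $R/(R\cap J_\ell)$. The ideal $R\cap J_\ell$ contains $\fq+\fp^s$ with $s=O(\ell+1)$, and $\Frac(R/\fp)$ is finite over $\bC(g)$. Hence $\rho(\ell)=O((\ell+1)^{b'})$. If $b'=0$, we are done.

Otherwise we use Okounkov bodies. The elements with $|h|<\infty$ generate a $\bZ^{K_1}$-graded domain of transcendence degree $b'$ over $\Frac\mA$. Choose a valuation of its fraction field which is trivial on $\mA$, has value group $\bZ^{b'}$, and refines the grading. Its residue field has finite degree over $\Frac\mA$, and this degree bounds the dimensions of the leaves. For large $H$, the bound is attained on a translate of the value semigroup of $\bC[H]$.

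By \cite{KK12}, the ratios $\rho(\ell)/\ell^{b'}$ and $\rho_H(\ell)/\ell^{b'}$ therefore converge to this degree times the volumes of the corresponding cones truncated by $|\cdot|\leq1$. The first limit is finite and positive, and the second increases to it as $H$ grows.
\end{proof}

We will consider the following condition on a divisor $\Gamma\in\mQ$ and a set $H$:
\begin{equation}\label{eq:N}
a_\Gamma\geq0\text{ on }\mU(H),\text{ and every }u\in\mU(H)\text{ with }a_\Gamma(u)=0\text{ vanishes on }\mA\setminus\{0\}.
\end{equation}
If $\mA=\bC$, it holds for $\Gamma=\Theta^\circ$.

\begin{lemma}\label{lem:rank}
Assume \eqref{eq:N}. Let $\tau$ be a neighborhood on which $\Gamma$, the $g_j$ and lifts of $H$ are linear. Let $\phi_\theta$ be the function $\xi\mapsto v_\xi(\theta)$ on $\tau$. For each $\ell$, the functions $\phi_\theta$ with $|\ini\theta|\leq\ell$ form finitely many classes modulo the linear functions in $\bZ^{K_0}$. Moreover, $\rho_\xi(\ell)\leq\rho(\ell)$ for all $\xi\in\tau$.
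\end{lemma}

\begin{proof}
For a function $\phi$ on $\tau$, let $\mG_\phi$ be the closed span of the $\theta$ with $\phi_\theta\geq\phi$, modulo the closed span of those among them with $\phi_\theta\neq\phi$. Multiplication by the $g_j$ makes $\mG=\bigoplus\mG_\phi$ a graded $\mA$-module.

We claim that $\mG$ is torsion-free. Let $p\in\mA$ be non-zero and homogeneous of weight $m$, and let $p(g)\in R$ be the same polynomial in the $g_j$. By \eqref{eq:N} and the finiteness of test directions, $a_{\Gamma+\epsilon\dv p(g)}\geq0$ on $\mU(H)$ for some $\epsilon>0$. So by Lemma \ref{lem:dual}(2), Lemma \ref{lem:rees}(2) applies to $p(g)$ and any finite set of rational rays in $\tau$.

Suppose that $p$ kills a non-zero combination $f$ of basis elements with $\phi_\theta=\phi$. Then each $\theta'$ occurring in $p(g)f$ satisfies $\phi_{\theta'}>\phi+m$ on some rational ray of $\tau$. Any one ray works for all but finitely many $\theta'$, so finitely many rays suffice. For these rays, the class of $f$ in $\mC/(t)$ is non-zero and is killed by $\widetilde{p(g)}$. This contradiction proves the claim.

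For a class $[\phi]$ modulo $\bZ^{K_0}$, let $\mG_{[\phi]}$ be the sum of its graded pieces. Fix $\xi\in\tau$. Write $[\phi]\leq[\phi']$ if some representatives satisfy $\phi\leq\phi'$ with equality at $\xi$. This is a partial order, because a linear function which is non-negative on $\tau$ and vanishes at $\xi$ is zero. The elements $\ini_\xi\theta$ form a basis of $\gr_\xi R$, and $\mA$ acts on it triangularly for this order. So $\gr_\xi R$ has a filtration with factors $\mG_{[\phi]}$. The same holds for $\mS$, if we require equality on a neighborhood instead of equality at $\xi$.

In both modules, the basis elements with $|\ini\theta|>\ell$ span a submodule contained in $J_\ell$. In $\mS$, this submodule is all of $\mS\cap J_\ell$. Each remaining class has positive rank by the claim. So these classes are finite in number, and their ranks add up to $\rho(\ell)$. The same sum bounds $\rho_\xi(\ell)$.
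\end{proof}

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:fujita}. Let $\xi$ be rational, with $\bC[H]\subset\gr_\xi R$ and $\rho_\xi\leq\rho$. Let $u\in\mU(H)$ be a rational direction vanishing on $\mA\setminus\{0\}$, and put
$$T:=\sup\{u(h)/|h|\ :\ h\in\bC[H]\text{ homogeneous},\ 0<|h|<\infty\},$$
with $\sup\emptyset=0$. Then $T<\infty$, and $u+\eta Tw+Mw'$ is non-negative on $\gr_\xi R$ for $M\gg0$.
\end{lemma}

\begin{proof}
Homogeneous elements of $\mS$ with $|h|=0$ are algebraic over $\mA$, since $\rho(0)<\infty$. So $u$ vanishes on them. If $u$ is non-trivial, it is divisorial over $\Frac\mA$. Take a normal projective model of $\Bbbk(y)$ over this field on which $u$ is a divisor. The homogeneous $h\in\bC[H]$ with $|h|<\infty$ are sections of $O(|h|)$ times a fixed divisor. Hence $T<\infty$.

Put $u'=u+\eta Tw$. As $\gr_\xi R$ is finitely generated, it suffices to show that $u'(h)\geq0$ for every term $h$ with $|h|<\infty$ of every $f\in\gr_\xi R$. Among such terms of an element, call \emph{leading} the one with least $u'$, ties being broken by the lexicographic order of weights. Suppose that the leading term $h$ of $f$ has $u'(h)<0$.

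For $\ell\gg0$, we can choose an integer $s$ with
$$s\,u(h)<-\eta T\ell/2,\qquad s|h|+\eta\ell/2\leq\ell.$$
Indeed, take $s=\lceil\ell/(2|h|)\rceil$ if $|h|>0$, and take $s$ large if $|h|=0$. Let $0\neq f'\in\bC[H]$ have all its terms outside $J_{\eta\ell/2}$, and let $h'$ be its leading term. Then $u(h')\leq\eta T\ell/2$. The term of $f^sf'$ of weight $\wt(h^sh')$ lies outside $J_\ell$, and its $u$-value is $s\,u(h)+u(h')<0$. Therefore $f^sf'\notin\bC[H]+J_\ell$. This gives $\rho_\xi(\ell)\geq\rho_H(\ell)+\rho_H(\eta\ell/2)$, contradicting \eqref{eq:fujita}.
\end{proof}

\subsection{Induction on the scale}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $\mathcal V$ be the real vector space of sequences spanned by $1$, the coefficients of $\Lambda_i$, and the reciprocals of the coordinates of $\xi_i$. It is finite-dimensional, so its elements have finitely many orders of magnitude. List the bounded ones as
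$$1=\mu^0\gg\mu^1\gg\dots\gg\mu^q=0.$$

Call a sequence $\Lambda_i'=\Lambda_i+\sum_lt_{l,i}\dv f_l$ \emph{admissible} if the sum is finite, $f_l\in\mE$, $0\leq t_l\in\mathcal V$, and $\lim\sum_lt_{l,i}v_i(f_l)<\kappa$. By (3) and convexity, $\Lambda_i'$ is $v_i$-complementary for almost all $i$. In particular its coefficients are bounded. We prove the following by induction on $j$.

\medskip\noindent
$(*_j)$ \emph{Every admissible sequence is within $O(\mu^j)$ of a polytope contained in $\mQ$.}
\medskip

The statement $(*_0)$ holds because $\Theta^\circ\in\mQ$. Assume $(*_j)$. Use the notation of Section \ref{sec:scale} for $\mu=\mu^j$, and fix an admissible sequence $\Lambda_i'$.

\medskip\noindent\emph{Step 1: condition \eqref{eq:N}.}
Suppose first that $j=0$. Assumption (3) gives $v_i(f)\geq\kappa$ for $f\in\mE$. So $\fp=\fm$, $\mA=\bC$, and \eqref{eq:N} holds. In this case we call every $u\in\mU(H)$ \emph{null}.

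If $j>0$, write
$$\Lambda_i'=\sum_{l=1}^N\beta_{l,i}\Gamma_l+\mu_ie_i,$$
where $\Gamma_l\in\mQ$, the sum is a convex combination, and $e_i$ converges to some divisor $e$. Discarding vertices, we may assume $\beta_l\gg\mu$ for all $l$. Let $\Gamma$ be the average of the $\Gamma_l$, and choose $H$ such that all $a_{\Gamma_l}\geq0$ on $\mU(H)$. Call $u\in\mU(H)$ \emph{null} if $a_\Gamma(u)=0$. Then $a_{\Gamma_l}(u)=0$ for all $l$, so $a_{\Lambda'_i}(u)=O(\mu_i)$.

Null directions are toroidal on a fixed model. So they have finitely many centers on $\Spec\mA$, all of them torus invariant. If $\mA\neq\bC$, choose a non-constant homogeneous $p\in\mA$ vanishing on those centers which are proper subvarieties. Choose $f\in\mE$ with $\ini f=p$.

Since $|p|=0$, there is $t\in\mathcal V$ with $t\gg\mu$ such that $\Lambda_i'+t_i\dv f$ is admissible. Apply $(*_j)$ to this sequence, and enlarge $H$ so that it works for the vertices of the new polytope. Every null $u$ now satisfies $t_iu(p)\leq O(\mu_i)$. Hence $u(p)=0$, and \eqref{eq:N} holds. It continues to hold when $H$ is enlarged further.

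\medskip\noindent\emph{Step 2: the inequality at scale $\mu$.}
Assume $j<q$. For null $u$ put $\alpha(u)=\lim a_{\Lambda_i'}(u)/\mu_i$. We have $m_{\Lambda_i'}\in\bR^r_{\geq0}$, and $\xi_i(m_{\Lambda_i'})$ is bounded by (2). So the coordinates of $m_{\Lambda_i'}$ are $O(\mu_i)$ on $K_1$ and $o(\mu_i)$ on $K_2$. If $j>0$, it follows that the non-negative vectors $m_{\Gamma_l}$ are supported on $K_0$, because $\beta_l\gg\mu$. In all cases, $w$ and $w'$ are null and $\alpha(w')=0$.

Choose $\kappa'>0$ with $\kappa'+\lim v_i(\Lambda_i'-\Lambda_i)<\kappa$, and choose $0<\eta<1$ with $\eta\,\alpha(w)\leq\kappa'$. Enlarge $H$ so that \eqref{eq:fujita} holds. Let $\tau$ be a neighborhood on which all the fixed data are linear. We claim that
\begin{equation}\label{eq:alpha}
\alpha(u)\geq0\qquad\text{for every rational null direction }u.
\end{equation}

Fix such a $u$, and let $T$ be as in Lemma \ref{lem:transfer}. Let $h\in\bC[H]$ be homogeneous with $0<|h|<\infty$. For almost all $i$, choose $f_i\in\mE$ which is linear near $\xi_i$ with initial form $h$, and put $G_i=\frac{\kappa'}{|h|}\dv f_i$. If there is no such $h$, put $G_i=0$ and omit the terms involving $h$ below.

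By the choice of $\kappa'$, the divisor $\Lambda_i'+\mu_iG_i$ is $v_i$-complementary for almost all $i$. The lc places in $\sigma$ of a complement form a union of rational cones. So this divisor is also $v_\xi$-complementary for a rational $\xi\in\tau$ very close to $\xi_i$. Let $E$ be the divisor of $\xi$. By Lemmas \ref{lem:rank} and \ref{lem:transfer}, the null direction $u^*=u+\eta Tw+Mw'$ is non-negative on $\gr_\xi R$ for $M\gg0$.

Suppose $j=0$, and put $\Lambda'=\lim\Lambda_i'$. Corollary \ref{cor:hls}, applied on $Y_E$, shows that $\Lambda'+G_i$ is $v_\xi$-complementary for almost all $i$.

Suppose $j>0$. Each $\Gamma_l$ is $v_\xi$-complementary by Lemma \ref{lem:dual}(2). Hence so are $\Gamma$ and the convex combination
$$\frac1N(\Lambda_i'+\mu_iG_i)+\sum_l\frac{1-\beta_{l,i}}N\Gamma_l=\Gamma+\frac{\mu_i}N(e_i+G_i).$$
Apply Lemma \ref{lem:tangent} on $Y_E$, to $E$ and the strict transforms of $\dv f_i$ and of the finitely many fixed prime divisors involved. For almost all $i$ and $0<\lambda\ll1$, it shows that $E$ plus the strict transform of $\Gamma'=\Gamma+\lambda(e+G_i)$ is an lc boundary. By Lemma \ref{lem:dual}(1) applied to the displayed divisors, and a passage to the limit, we also have $m_{\Gamma'}\in\bR^r_{\geq0}$ for small $\lambda$. So $A_{C,\Gamma'}(E)\geq0$. Since $-E$ is ample, $\Gamma'$ is $v_\xi$-complementary.

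In both cases, Lemma \ref{lem:dual}(1) applied to $u^*$ gives
$$\alpha(u)+\eta T\alpha(w)\geq\kappa'\,\frac{u(h)}{|h|}.$$
Taking the supremum over $h$, we get $\alpha(u)\geq(\kappa'-\eta\,\alpha(w))T\geq0$. This proves \eqref{eq:alpha}.

\medskip\noindent\emph{Step 3: the next scale.}
If $j=0$, then \eqref{eq:alpha} says that $\lim\Lambda_i'\in\mQ$. If $0<j<q$, then \eqref{eq:alpha} and the finiteness of test directions give $\Gamma+\lambda e\in\mQ$ for some $\lambda>0$. Moreover
$$\Lambda_i'=\sum_l\Big(\beta_{l,i}-\frac{\mu_i}{\lambda N}\Big)\Gamma_l+\frac{\mu_i}\lambda(\Gamma+\lambda e)+o(\mu_i),$$
and the combination on the right is convex for almost all $i$.

In both cases $\Lambda_i'$ is within $o(\mu^j)$ of a polytope contained in $\mQ$. The distance to a polytope is comparable to the largest violation of finitely many defining inequalities, so it is comparable to an element of $\mathcal V$. It is therefore $O(\mu^{j+1})$. This proves $(*_{j+1})$.

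\medskip\noindent\emph{Step 4: conclusion.}
By $(*_q)$ and Step 1, condition \eqref{eq:N} holds for $\mu=0$. By Lemma \ref{lem:rank}, all the functions $\phi_\theta$ form finitely many classes modulo linear functions. So all $\theta$ are linear on one neighborhood. There $\gr_\xi R=\mS$, and $\mS$ is finitely generated because we may take $\xi$ rational.
\end{proof}

\section{Constructibility of minimizers for families of germs}

We return to the setting of the introduction. Fix a rational triangulation of $P$. We consider one simplex $\Sigma$ at a time, with vertices $c^0,\dots,c^p$ and with $\Sigma^\circ\subset P^\circ$.

\subsection{The cone construction}

Let $X\to Z\ni o$ be a fiber. The divisors $L_{c^j}$ are nef, hence semiample. Choose $q$ such that all $M_j=qL_{c^j}$ are Cartier and globally generated. Put
$$\mR=\bigoplus_{\alpha\in\bN^{p+1}}H^0\Big(X,\sum\alpha_jM_j\Big),\qquad C=\Spec\mR,$$
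and let $x\in C$ be the vertex over $o$. After stratifying $B$, these cones form flat families.

The total space of $\bigoplus\mO_X(-M_j)$ is proper and birational over $C$. Let $F_0,\dots,F_p$ be its coordinate hyperplanes. For $c=\sum\epsilon_jc^j\in\Sigma^\circ$, the pullback of $\Delta_c$ plus $\sum(1-\epsilon_j/q)F_j$ is the crepant pullback of a klt boundary $\Lambda_c$ on $C$. Likewise, the pullback of a complement of $X$ plus $\sum F_j$ gives a complement of $C$. So a simplicial cone $\sigma$ of lc places of $X$ centered over $o$ gives a cone $\sigma\times\bR^{p+1}_{\geq0}$ as in Section \ref{sec:places}.

A valuation $v$ on $X$ and a vector $\ell\in\bR_{>0}^{p+1}$ define a valuation $\hat v$ on $C$, with
$$\hat v(f)=v(f)+\ell(\alpha)\quad(f\in\mR_\alpha),\qquad A_{C,\Lambda_c}(\hat v)=A_c(v)+\ell(\epsilon)/q.$$
We take for $\mE$ the set of non-zero elements of the spaces $\mR_\alpha$ which vanish at $x$. The next result is a quantitative form of the existence of special complements in \cite{LXZ22, XZ25, HMQWZ26}.

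\begin{proposition}\label{prop:alpha}
Let $c\in\Sigma^\circ$ be rational, $v=v_c$, and $q/\epsilon_j\leq\ell_j\leq2q/\epsilon_j$. Put $\kappa=1/(8d+8)$. Then $A_{C,\Lambda_c}(\hat v)\leq d+2p+2$, and $\Lambda_c+\frac{\kappa}{\hat v(f)}\dv f$ is $\hat v$-complementary for all $f\in\mE$. In particular $v(\fm_o)\geq\kappa$.
\end{proposition}

\begin{proof}
The first statement follows from Lemma \ref{lem:basic}. By Theorem \ref{thm:sd}, $v$ lies in a cone of lc places and has $\bQ$-linearly independent weights there. So every element of $\mE$ is linear near $\hat v$.

Let $f\in\mR_\alpha$, and choose a rational $\lambda\in[\hat v(f),2\hat v(f)]$. Then $\alpha_j/\lambda\leq\epsilon_j/q$ for all $j$. So there is a divisor $G=\frac1\lambda\dv f+G'\sim_\bQ L_c$ on $X$, where $G'$ is a rational multiple of the divisor of a multi-homogeneous $g'\in\mR$ with $v(g')=0$. In particular $v(G)\leq1$.

Let $H$ contain $\ini f$, the form $\ini g'$ if it is non-constant, and generators of $\gr_v\bigoplus_mH^0(mL_c)$. Let $u\in\mU(H)$, and let $\hat v_s$ be the perturbation \eqref{eq:dir} of $\hat v$ in the direction $u$. It is given by a valuation $v_s$ on $X$ and a shift by the degree. Define $u(G)$ by linearity, so that $u(G)\geq u(\ini f)/\lambda\geq0$.

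For small $s$, we have $\hat v_s\geq\hat v$ on lifts of the generators, and $\hat v_s\geq\hat v/2$ on all of $\mR$. Every section $f'$ of $mL_c$ is a sum of monomials in these lifts of value at least $\hat v(f')$, plus a remainder of arbitrarily large value. Hence $\hat v_s\geq\hat v$ on $H^0(mL_c)$.

Put $\gamma=1/(2d+2)$. On the subspace of sections of $mL_c$ vanishing along $\gamma mG$, we get $\hat v_s\geq\hat v+s\gamma m\,u(G)$. This subspace is a copy of $H^0((1-\gamma)mL_c)$. As $m\to\infty$, its share of the sum defining $\I(L_c,v)$ is at least $e^{-\gamma v(G)}(1-\gamma)^d\geq\frac12$.

The shift by the degree cancels between the two factors of $\W_c$. So minimality gives
$$0\leq\log\frac{\W_c(v_s)}{\W_c(v)}\leq s\,a_{\Lambda_c}(u)+\log\frac{1+e^{-s\gamma u(G)}}2.$$
Letting $s\to0$, we get $a_{\Lambda_c}(u)\geq\gamma u(G)/2\geq\kappa\,u(\ini f)/\hat v(f)$. Now apply Lemma \ref{lem:dual}(2). The last statement holds because a complement has coefficients at most one.
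\end{proof}

\subsection{Finitely many families of cones}

The two arguments below follow \cite{Xu20, BLX22}. The additional point in the first is uniformity up to $\partial P$.

\begin{proposition}\label{prop:bounded}
There are a morphism $U\to B$ of finite type and a family of $\bQ$-complements $\Theta_s$, $s\in U$, with the following property. For all $t\in B$ and rational $c\in P^\circ$, the minimizer of the fiber over $t$ is an lc place of $\Theta_s$ for some $s$ over $t$.
\end{proposition}

\begin{proof}
By compactness it suffices to treat $c$ near a fixed $b\in P$. Let $X\to Z\ni o$ be a fiber and $v=v_c$. We may assume $2c-b\in P$, so that $A_b(v)\leq2A_c(v)\leq2d$.

Extract divisors spanning a cone of lc places which contains $v$, for a complement as in Theorem \ref{thm:sd}, and apply Corollary \ref{cor:hls}. We get $\sum a_l\Theta_l\geq\Delta_b$, where $a_l\geq a_0$ and the $\Theta_l$ are $N$-complements. The numbers $a_0$ and $N$, and the neighborhood of $b$, do not depend on the fiber. The function $A_{X,\Theta_l}$ is non-negative and convex on the cone, and it vanishes on the rays. So $v$ is an lc place of each $\Theta_l$.

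Let $\Delta'$ be the part of $\Theta_1$ supported on $\sum\mD_{j,t}$. Put $M=H^0(X,-N(K_X+\Delta'))$, and put $\Theta(f)=\Delta'+\frac1N\dv f$ for $0\neq f\in M$. Near the fiber over $o$, we have $\Theta_1=\Theta(f_1)$ for some $f_1$. Replacing $\Theta_1$ by $\Theta(f)$ preserves the inequality $\sum a_l\Theta_l\geq\Delta_b$. Hence
$$a_1\,v(f_1/f)\leq A_b(v)\leq2d\qquad\text{for all }f.$$
Since $v(\fm_o)\geq\kappa$, the submodule $M'=\{f\mid v(f/f_1)\geq0\}$ contains $\fm_o^hM$ for a uniform integer $h$.

Let $M_0\subset M$ be any finite-dimensional subspace which surjects onto $M/\fm_o^{h+1}M$. By Nakayama's lemma, $M_0\cap M'$ generates $M'$ at $o$. For general $f\in M_0\cap M'$, Bertini's theorem shows that $\Theta(f)$ is a complement, and $v$ is an lc place of it.

There are finitely many choices of $\Delta'$. After stratifying $B$ and passing to finite covers, the spaces $M_0$ can be chosen as the fibers of vector bundles. Being lc over $o$ is a constructible condition on these bundles, and this gives $U$.
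\end{proof}

After stratification and finite \'etale covers, $U$ is smooth and $(\mX_U,\Theta+\sum\mD_j)$ has a fiberwise log resolution whose strata have irreducible fibers. We also let it resolve the divisor of a section $f_0\in\mE$ which vanishes on all $\mD_j$. Each connected component of $U$ then carries finitely many cones $\sigma$ of lc places whose interior valuations are centered over $o$.

\begin{lemma}\label{lem:invariance}
For rational $\xi\in\sigma^\circ$, the numbers $\dim\gr^\lambda_{v_\xi}\mR_\alpha$ are constant on the corresponding component of $U$. Consequently, so is $\W_c(v_\xi)$ for all $\xi\in\sigma^\circ$ and $c\in\Sigma^\circ$.
\end{lemma}

\begin{proof}
We may assume that the base is a smooth curve, with local parameter $g$ at a point $s$. A rational choice of $\ell$ gives a toroidal divisor $E$ over the family of cones, centered along the vertices. Let $\mathcal F$ be the image of its filtration on the ring of the fiber $C_s$. By flatness, $\mathcal F$ has the same multigraded Hilbert function as the valuation filtration of a very general fiber.

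Adding $C_s=\dv g$ to the family of complements gives a complement of the total space. So $\gr_{\mathcal F}$ is finitely generated and reduced by Lemma \ref{lem:rees}(3). The filtration $\mathcal F$ is contained in that of $\ord_{E_s}$.

By \cite[Theorem 2.18]{Xu20}, in a family of klt singularities with a fiberwise log resolution, a toroidal divisor of log discrepancy less than one has constant volume. This applies to $E$ after moving the complement slightly towards $\Lambda_c$. So the two filtrations have the same volume. By Rees' theorem on multiplicities, their ideals of sufficiently divisible index have the same integral closure. As $\gr_{\mathcal F}$ is reduced, the filtrations coincide. The last statement follows by continuity.
\end{proof}

\section{Wall crossing and application to K-semistability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Stratify $B$ so that the image of each component of $U$ is a union of strata. It suffices to treat one stratum and one simplex $\Sigma$.

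By Proposition \ref{prop:bounded} and Lemma \ref{lem:invariance}, $\W(t,c)$ is independent of $t$ for rational $c$, and then for all $c$ by Lemma \ref{lem:basic}. Fix $t$, and choose one point over $t$ in each relevant component of $U$. By Lemma \ref{lem:invariance} and uniqueness of minimizers, all $v_c$ lie in the finitely many cones over these points. For the same reason, the same weights give the minimizers on every other fiber of the stratum.

\medskip\noindent\emph{Finitely many cones.}
Call a relatively open rational polyhedral cone $\tau$ in one of the $\sigma^\circ$ \emph{good} if $\gr_\xi\mR$ is a fixed finitely generated algebra for $\xi\in\tau$, graded by $\alpha$ and by the lattice dual to the span of $\tau$. We claim that finitely many good cones contain the weights of all $v_c$ with $c\in\Sigma^\circ$ rational.

Otherwise, enumerate the good cones, and choose $c_i$ such that the weight $\xi_i$ of $v_{c_i}$ avoids the first $i$ of them. Almost all $\xi_i$ lie in one $\sigma$. Take the smallest rational subspace containing almost all of them. After a toroidal subdivision, we may assume that $\sigma$ spans this subspace and that $\xi_i\in\sigma^\circ$. Choose the vectors $\ell_i$ in Proposition \ref{prop:alpha} very general. Then $(\xi_i,\ell_i)$ and $\Lambda_{c_i}$ satisfy the hypotheses of Theorem \ref{thm:core}. The graded ring does not depend on $\ell$, so almost all $\xi_i$ lie in one good cone. This contradiction proves the claim.

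A good cone $\tau$ stays good at every point of its component of $U$. Indeed, take a basis as in Proposition \ref{prop:basis} at another point. By Lemma \ref{lem:invariance}, the function $\sum_\theta e^{-\hat v(\theta)}$ on $\tau\times\bR_{>0}^{p+1}$ is the same as at the first point, so it is smooth. All its summands are convex, so each of them is differentiable. Thus each piecewise linear function $\hat v(\theta)$ is linear.

\medskip\noindent\emph{Definability.}
Fix a good cone $\tau$. The Hilbert function of its multigraded algebra is quasi-polynomial on the cones of a finite rational fan. So
\begin{equation}\label{eq:DH}
\I(L_c,v_\xi)=\int e^{-\xi(\chi)}\varrho(c,\chi)\,d\chi\qquad(c\in\Sigma^\circ,\ \xi\in\tau),
\end{equation}
where $\varrho$ is a polynomial with rational coefficients on each of finitely many rational polyhedra. Integrate one variable at a time. On each of finitely many semi-algebraic sets, the result is a finite sum of rational functions times exponentials of polynomials in $(c,\xi)$. The function $A_c(v_\xi)$ is affine in $c$ and linear in $\xi$. Hence $\W_c(v_\xi)$ is definable.

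With $\tau$ running through our finitely many good cones, we have
\begin{equation}\label{eq:inf}
\W(t,c)=\min_\tau\ \inf_{\xi\in\tau}\W_c(v_\xi)
\end{equation}
for rational $c\in\Sigma^\circ$, and then on all of $\Sigma^\circ$ by Lemma \ref{lem:basic}. This proves (1).

\medskip\noindent\emph{Chambers.}
For each $\tau$, the set of $c$ for which $\W(t,c)$ is attained on $\tau$ is definable. For rational $c=\sum\epsilon_jc^j$ in this set, the stable degeneration is the Proj of the part of the fixed algebra $\gr_\xi\mR$ lying over the ray of $\epsilon$. By variation of GIT for a torus, it is constant on the pieces of a finite polyhedral decomposition of $\Sigma^\circ$. This decomposition can be chosen for all fibers at once. To see this, take a rational $\xi\in\tau$; by the proof of Lemma \ref{lem:invariance}, the algebras are the fibers of one finitely generated algebra over $U$, so their generators have finitely many degrees.

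The degeneration of $\mD_{j,t}$ is the divisorial part of the subscheme defined by the initial ideal $\ini_\xi I_j$. It is supported on $\dv(\ini f_0)$, so it is torus invariant. For $\xi'$ near $\xi$, the theory of standard bases gives $\ini_{\xi'}I_j=\ini_{\xi'}\ini_\xi I_j$. This is a flat limit of torus translates of $\ini_\xi I_j$, so it has the same divisorial part. The degenerate divisor is thus locally constant on $\tau$, and hence constant. A cell decomposition compatible with all these sets proves (2).

If $\mX=\mZ$, then $\vol(v_\xi)$ is a rational function with rational coefficients on each $\tau$. We repeat the argument with $A_c(v_\xi)^d\vol(v_\xi)$ in place of $\W_c(v_\xi)$, and all sets become semi-algebraic over $\bQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kss}]
For (1), write $\beta_c(v)=A_c(v)-S(L_c,v)$, where $S$ is the expected order of vanishing. A fiber is K-semistable if and only if $\beta_c\geq0$ on all valuations. Jensen's inequality gives $\W_c(v)\geq\vol(L_c)e^{\beta_c(v)}$. On the other hand, $\W_c(sv)=\vol(L_c)(1+s\beta_c(v)+o(s))$ as $s\to0$. So K-semistability is equivalent to $\W(t,c)\geq\vol(L_c)$.

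By \eqref{eq:inf}, this is equivalent to $\beta_c(v_\xi)\geq0$ on the finitely many cones $\tau$. There $S(L_c,v_\xi)=\int\xi(\chi)\varrho\,d\chi\big/\int\varrho\,d\chi$. So the condition is semi-algebraic in $c$, and it depends only on the stratum of $t$.

For (2), use the canonical linearization of $L_c$. Then $\W_c(\wt_\xi)$ is an integral of the form \eqref{eq:DH}, determined by the weight decomposition of $\mR$. By generic flatness, this decomposition is constant on the pieces of a finite stratification of $B$. The condition $\W_c(\wt_\xi)=\W(t,c)$ is therefore definable, and it takes finitely many forms.
\end{proof}

\begin{remark}\label{rk:compare}
For a projective couple $(X,\sum D_j)$, the set of log Fano coefficients is a finite union of relative interiors of rational polytopes. So its whole K-semistable domain is semi-algebraic.

For a family $(\mX,c\mD)\to B$ with $\mD\sim_\bQ-K_{\mX/B}$ as in \cite{Zho23a}, stratify $B$ so that $\lambda=\min\{1,\lct(\mX_t;\mD_t)\}$ is constant, and take $P=[0,\lambda]$. On each cone $\tau$, the function $\beta_c(v_\xi)$ is affine in $c$ and linear in $\xi$, with rational coefficients. We recover the finiteness and rationality of the walls in \cite[Theorem 1.1]{Zho23a}.
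\end{remark}

\begin{remark}
The family cannot be replaced by a bound on the dimension and the coefficients alone. For integers $0<a<b$, let $X$ be the toric Fano surface with rays $(\pm a,-1)$ and $(\pm b,1)$. Let $D\in|-K_X|$ be given by the character $(0,-1)$. The anticanonical polygon has barycenter $\big(0,\frac{b-a}{3(a+b)}\big)$. So the toric pair $(X,cD)$ is K-semistable exactly when $\frac c{1-c}=\frac{b-a}{3(a+b)}$. Every rational number in $(0,\frac14)$ is therefore a wall for some $(X,D)$.
\end{remark}

\end{document}
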